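\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsthm,amsmath,enumerate,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setting}[theorem]{Setting}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\HH}{\mathbb H}
\newcommand{\LL}{\mathbb L}
\newcommand{\Sm}{\mathbb S}
\newcommand{\N}{\mathrm N}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\df}{\mathrm{def}}
\newcommand{\sm}{\setminus}
\newcommand{\One}{\mathbf{(\diamond1)}}
\newcommand{\Two}{\mathbf{(\diamond2)}}

\title{The approximate Loebl--Koml\'os--S\'os Conjecture:\\
A short proof without regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Hladk\'y, Koml\'os, Piguet, Simonovits, Stein and Szemer\'edi showed in a
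series of four papers that, for $\alpha>0$ and $k$ large in terms of $\alpha$,
a graph in which a $(\frac12+\alpha)$-fraction of the vertices have degree at
least $(1+\alpha)k$ contains all trees on $k$ vertices. We give a short,
self-contained proof. In place of the regularity lemma and the sparse
decomposition we use a fractional matching of the host graph whose weights are
all $O(1/k)$. A minimum cut then leads to one of two configurations. In one of
them the tree is embedded with the help of Hall's theorem, and in the other
greedily.
\end{abstract}

\noindent
{\bf Mathematics Subject Classification:} 05C35 (primary), 05C05, 05C70 (secondary).\\
{\bf Keywords:} Loebl--Koml\'os--S\'os Conjecture; tree embedding; fractional
matching; sparse graph.

\section{Introduction}

The following conjecture asks whether a large median degree is enough to force
all trees of a given order.

\begin{conjecture}[Loebl--Koml\'os--S\'os Conjecture~\cite{EFLS}]\label{conj}
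If at least half of the vertices of a graph have degree at least $k-1$, then
every tree on $k$ vertices is a subgraph of it.
\end{conjecture}

The purpose of this paper is a new proof of its approximate version.

\begin{theorem}[Hladk\'y, Koml\'os, Piguet, Simonovits, Stein,
Szemer\'edi~\cite{I,II,III,IV}]\label{thm:main}
Given $\alpha>0$, there is $k_0$ with the following property. If $k>k_0$, and
$G$ is a graph of order $n$ in which at least $(\frac12+\alpha)n$ vertices have
degree at least $(1+\alpha)k$, then $G$ contains every tree of order $k$.
\end{theorem}

For $k$ linear in $n$, Theorem~\ref{thm:main} is due to Piguet and
Stein~\cite{PS}, who extended work of Ajtai, Koml\'os and
Szemer\'edi~\cite{AKS}. In that range Conjecture~\ref{conj} is known for large
$n$~\cite{Zhao,Cooley,HP}. These proofs use the regularity lemma, which gives no
information when $n$ is much larger than $k$. The general case is handled
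in~\cite{I,II,III,IV}, in about two hundred pages, by decomposing $G$, finding a
rough structure in the decomposition, refining it to one of ten configurations,
and embedding the tree in each of them. We know of no other proof. The reduction
to dense graphs of Pokrovskiy~\cite{Pok1} requires trees of bounded degree. The
Erd\H os--S\'os Conjecture has recently been given a short proof by GPT-6 Astra
(see~\cite{RS,Wood}), but it does not apply directly, as the average degree in
Theorem~\ref{thm:main} can be close to $3k/4$.

Our proof needs no decomposition of $G$. We cut the tree into \emph{shrubs} of
bounded order and embed them along the edges of a fractional matching of $G$
with weights $O(1/k)$. Such a matching can do the work of a matching of regular
pairs, for two reasons. First, after any $k$ vertices are removed, all but a
bounded amount of the remaining weight lies in a subgraph of large minimum
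degree (Lemma~\ref{lem:greedy}). Second, the matching can be turned into a
tiling by shrubs whose roots are placed at random (Lemma~\ref{lem:tiling}). The
only results we quote are the max-flow min-cut theorem, Hall's theorem,
Hoeffding's inequality and the Lov\'asz Local Lemma.

Several ingredients come from earlier work. The partition of the tree is a
simple form of the one in~\cite{AKS,PS,HP,IV}. The idea of placing the
cut-vertices in two adjacent sets, one with room for $k$ vertices and the other
for $k$ or $k/2$, and of finding these sets by matching theory, is
from~\cite{AKS,PS,II}. Edge-minimality and the separate treatment of huge degrees
follow~\cite{I}, and the proportional random splitting and the sequential
cleaning follow~\cite{III}. Fractional matchings in cluster graphs, including
oriented ones, are used to embed trees in~\cite{Pok2,DPRS}. Building trees from
matchings between random vertex classes is familiar from work on spanning trees,
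see~\cite{KSS,KM}. What we add is the use of fractional matchings with small
weights in the sparse graph itself, and the dichotomy of Lemma~\ref{lem:obtain}.

Section~\ref{sec:notation} contains notation and preliminaries. In
Section~\ref{sec:conf} we define the two configurations and reduce
Theorem~\ref{thm:main} to three lemmas. These are proved in
Sections~\ref{sec:obtain}, \ref{sec:clean} and~\ref{sec:embed}.

\section{Notation and basic facts}\label{sec:notation}

\subsection{General notation}

We write $\N(v)$ for the neighbourhood of $v$, and $\deg(v,X):=|\N(v)\cap X|$.
For vertex sets $X$ and $Y$, which may intersect, put
$e(X,Y):=\sum_{v\in X}\deg(v,Y)$ and $\vol(X):=\sum_{v\in X}\deg(v)$. The
notation $a\gg b$ means that $b>0$ is small enough in terms of $a$ and all
constants chosen before $a$. In a rooted tree, the \emph{depth} of a vertex is
its distance from the root.

\subsection{Common setting}

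It suffices to prove Theorem~\ref{thm:main} for $\alpha\le\frac12$. We argue by
contradiction, and work in the following setting throughout.

\begin{setting}\label{setting}
Let $\eta:=\alpha/6$, and choose constants
\[
\eta\gg\eps\gg\frac1{\Omega^*}\gg\gamma\gg\delta\gg\frac1D\gg\zeta\gg\frac1{k_0}\;,
\]
where $\Omega^*$ and $D$ are integers. Let $k>k_0$ and
$K:=\lceil(1+\alpha)k\rceil$, so that $k\le(1-3\eta)K$. Let $T$ be a rooted tree
of order $k$. Let $G$ be an $n$-vertex graph that does not contain $T$ and has at
least $(\frac12+\alpha)n$ vertices of degree at least $K$, and let $G$ be
edge-minimal with these properties.
\end{setting}

By minimality, every edge of $G$ has an end of degree exactly $K$. Since a graph
of minimum degree at least $k$ contains $T$, we also have
\begin{equation}\label{eq:degen}
e(G')\le k\,|V(G')|\qquad\text{for every subgraph $G'$ of $G$.}
\end{equation}
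In particular, $\sum_{j\ge1}|\{v:\deg(v)>jK\}|\le 2e(G)/K\le2n$. As the harmonic
series diverges, we can fix an integer $\Omega$ with $1\le\Omega\le\Omega^*$ for
which the set $\HH:=\{v:\deg(v)>\Omega K\}$ of \emph{huge} vertices satisfies
\begin{equation}\label{eq:huge}
|\HH|\le\eps^6n/\Omega\;.
\end{equation}
Every neighbour of a huge vertex has degree $K$, and so is not huge. Let $\Sm$
be the set of vertices of degree less than $K$, and let
$\LL:=V(G)\sm(\HH\cup\Sm)$. Then
\begin{equation}\label{eq:surplus}
|\LL|-|\Sm|\ge2\alpha n-|\HH|\;.
\end{equation}

\subsection{Cutting trees}

Given a set $W\subseteq V(T)$ that contains the root, we call the components of
$T-W$ \emph{shrubs}. Each shrub is rooted at its vertex closest to the root of
$T$, and the parent of this vertex is the \emph{anchor} of the shrub. A shrub is
an \emph{end shrub} if the anchor is its only neighbour in $W$, and is
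\emph{internal} otherwise.

\begin{lemma}\label{lem:cut}
There are a set $W$ of at most $4k/D$ vertices containing the root, and a naming
$T_A,T_B$ of the colour classes of $T$, such that the following hold for
$W_A:=W\cap T_A$ and $W_B:=W\cap T_B$.
\begin{enumerate}[(a)]
\item Every shrub has at most $D$ vertices.
\item No internal shrub has a neighbour in $W_B$.
\item The shrubs anchored in $W_B$ contain at most half of the vertices that lie
in end shrubs.
\end{enumerate}
\end{lemma}

\begin{proof}
While more than $D$ vertices remain, take a deepest vertex whose remaining
subtree has more than $D$ vertices, put it in $W$, and discard that subtree. Then
add the root to $W$. Now $|W|\le k/D+1$ and (a) holds. Name the colour classes so
that the end shrubs anchored in $T_B$ have total order at most that of the end
shrubs anchored in $T_A$.

Each internal shrub contains the parent of a vertex of $W$, so at most $2|W|$
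edges join $W$ to internal shrubs. Add to $W$ all vertices of internal shrubs
that have a neighbour in $W_B$. This at most triples $|W|$, and the new vertices
lie in $T_A$. The old end shrubs are unchanged, and no other shrub now has a
neighbour in $W_B$. Thus (b) and (c) hold.
\end{proof}

We fix such a set $W$. By (b), if a vertex of $W$ has its parent in a shrub, then
it lies in $W_A$, and the parent has even depth in that shrub.

\subsection{Fractional matchings}

An \emph{arc} is an ordered pair $(u,v)$ with $uv\in E(G-\HH)$. We call $u$ its
\emph{tail} and $v$ its \emph{head}. For a non-negative function $g$ on the arcs,
let
\[
g^+(u):=\sum_v g(u,v)\;,\qquad g^-(v):=\sum_u g(u,v)\;,\qquad
g^+(X):=\sum_{u\in X}g^+(u)\;.
\]
Thus $g^+$ and $g^-$ vanish on $\HH$. A vertex $v$ is a \emph{tail of $g$} if
$g^+(v)>0$, and a \emph{head of $g$} if $g^-(v)>0$.

\begin{definition}[\bf Fractional matching]
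We call $g$ a \emph{fractional matching} if $g^+(v)+g^-(v)\le1$ for all $v$. It is
\begin{itemize}
\item \emph{balanced} if $g^+(v)\le\frac12$ and $g^-(v)\le\frac12$ for all $v$,
\item \emph{$\beta$-spread} if every arc has weight at most $1/(\beta K)$, and
\item \emph{$\beta$-robust} if it is $\beta$-spread and every non-zero value of
$g^+$ or $g^-$ is at least $\beta$.
\end{itemize}
\end{definition}

A \emph{$g$-copy} of a rooted tree is a copy in $G$ in which the vertices of even
depth are tails of $g$, and the vertices of odd depth are heads of $g$.

\section{Two types of configurations}\label{sec:conf}

\subsection{The configurations}

A configuration is a quadruple $(A,B,f,g)$, where $A\subseteq V(G)$ and
$B\subseteq\LL$ are not necessarily disjoint, $f$ is a balanced fractional
matching, and $g$ is a fractional matching. The sets $A$ and $B$ will host $W_A$
and $W_B$. Shrubs will be attached to $A$ using $g$, and to $B$ using $f$.

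\begin{definition}[\bf Configuration $\One$]
The quadruple is in \emph{Configuration $\One(h)$} if $g$ is balanced, and for
all $a\in A$ and $b\in B$,
\begin{equation}\label{eq:c1}
2g^+(\N(a))\ge h\qquad\text{and}\qquad 2f^+(\N(b))\ge h\;.
\end{equation}
\end{definition}

\begin{definition}[\bf Configuration $\Two$]
The quadruple is in \emph{Configuration $\Two(h)$} if for all $a\in A$ and
$b\in B$,
\begin{equation}\label{eq:c2}
g^+(\N(a))\ge h\qquad\text{and}\qquad 2f^+(\N(b)\sm A)+3\deg(b,A)\ge h\;.
\end{equation}
\end{definition}

A used vertex blocks arcs of total weight at most $1$. So in $\Two(h)$ we can
expect to attach about $h$ vertices to $A$, and about $h/2$ to $B$, without
planning ahead. In $\One(h)$ we need to attach about $h$ vertices in all, and a
greedy approach would lose a factor of two. There we use a tiling instead.

\begin{definition}[\bf Clean configuration]
A configuration is \emph{clean} if $A\neq\emptyset$, both $f$ and $g$ are
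$\gamma$-robust, and
\begin{itemize}
\item every vertex of $A$ has at least $\gamma K$ neighbours in $B$, and
\item every vertex of $B$, and every tail of $g$, has at least $\gamma K$
neighbours in $A$.
\end{itemize}
\end{definition}

The condition on tails will allow us to return to $A$ after embedding an internal
shrub.

\subsection{The main lemmas}

Put $\kappa:=\eps^2/(4\Omega)$.

\begin{lemma}\label{lem:obtain}
There is a quadruple $(A,B,f,g)$ in Configuration $\One(h)$ or $\Two(h)$, with
$h=(1-3\eps)K$, such that $f$ and $g$ are $\eps$-spread,
\begin{equation}\label{eq:rich}
e(A,B)\ge\eps^3Kn\;,\qquad\text{and}\qquad
g^+(\N(a))\ge\kappa\deg(a)\quad\text{for all $a\in A$.}
\end{equation}
\end{lemma}

\begin{lemma}\label{lem:clean}
If there is a quadruple as in Lemma~\ref{lem:obtain}, then there is a clean
Configuration $\One(h)$ or $\Two(h)$ with $h=(1-8\eps)K$.
\end{lemma}

\begin{lemma}\label{lem:embed}
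If there is a clean Configuration $\One(h)$ or $\Two(h)$ with $h=(1-8\eps)K$,
then $G$ contains $T$.
\end{lemma}

Together these lemmas contradict Setting~\ref{setting}, and so they prove
Theorem~\ref{thm:main}.

\section{Obtaining a configuration}\label{sec:obtain}

\subsection{A minimum cut}

The next lemma plays the part that the Gallai--Edmonds theorem plays in the dense
case.

\begin{lemma}\label{lem:flow}
There are a function $m$ from the arcs to $[0,1/(\eps K)]$ with $m^+\le1$ and
$m^-\le1$, and a partition $V(G)\sm\HH=I\cup J\cup R$, such that the following
hold with $\rho:=e(I,I\cup R)/(\eps K)$.
\begin{enumerate}[(a)]
\item $m^+(v)=1$ for all $v\in J\cup R$, and
$\sum_{v\in I}(1-m^+(v))=|I|-|J|-\rho$.
\item $m(u,v)=0$ whenever $u\in J\cup R$ and $v\in J$.
\item Every vertex of $I$ has at most $\eps K$ neighbours in $I\cup R$, and every
vertex of $R$ has at most $\eps K$ neighbours in $I$.
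\end{enumerate}
\end{lemma}

\begin{proof}
Let $V:=V(G)\sm\HH$. Form a network with two nodes $v',v''$ for each $v\in V$.
Join the source to each $v'$, and each $v''$ to the sink, with capacity $1$. For
each arc $(u,v)$, join $u'$ to $v''$ with capacity $1/(\eps K)$. Let $m$ be given
by a maximum flow. The cut whose source side consists of the source, the nodes
$v'$ with $v\in I$, and the nodes $v''$ with $v\in J$ has capacity
\[
|V|-|I|+|J|+\frac{e(I,V\sm J)}{\eps K}\;.
\]
Replacing $(I,J)$ by $(I\sm J,J\sm I)$ does not increase this capacity. Indeed,
$|J|-|I|$ is unchanged, and the new edge count is
\[
e(I\sm J,V\sm J)+e(I\sm J,I\cap J)\le e(I\sm J,V\sm J)+e(I\cap J,V\sm J)
=e(I,V\sm J)\;.
\]
So there is a minimum cut with $I\cap J=\emptyset$. Put $R:=V\sm(I\cup J)$.

By the max-flow min-cut theorem, the value of the flow is $|V|-|I|+|J|+\rho$, all
edges leaving the source side are saturated, and no edge entering it carries
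flow. This gives (a) and (b). It also shows that every arc from $I$ to $I\cup R$
has weight $1/(\eps K)$, and (c) follows since $m^+,m^-\le1$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:obtain}}

Take $m,I,J,R,\rho$ from Lemma~\ref{lem:flow}. We write $I_\LL:=I\cap\LL$ and
$I_\Sm:=I\cap\Sm$, and similarly for $J$ and $R$. For each arc $(u,v)$ define
\[
f(u,v):=\frac{m(u,v)}2\;,\qquad
g(u,v):=(1-\eps)\,m(u,v)\,\mathbf 1_{u\in J}+\frac{\eps}{2\Omega K}\;.
\]
Clearly, $f$ is a balanced fractional matching. By Lemma~\ref{lem:flow}(b), the
first term of $g$ is supported on arcs from $J$ to $I\cup R$, so it contributes
at most $1-\eps$ to $g^+(v)+g^-(v)$. The second term contributes at most $\eps$.
Hence $g$ is a fractional matching too. Both are $\eps$-spread. Let
\[
A:=\big\{v\in V(G): g^+(\N(v))\ge\max\{h,\kappa\deg(v)\}\big\}\;.
\]
For $b\in\LL$, let $\df(b):=\sum_{v\in\N(b)\sm A}(1-m^+(v))$, and put
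\[
B:=\{b\in\LL:\df(b)\le2\deg(b,A)+\eps K\}\;.
\]
Each $b\in B$ satisfies
\[
2f^+(\N(b)\sm A)+3\deg(b,A)=\deg(b)+2\deg(b,A)-\df(b)\ge(1-\eps)K\;.
\]
So $(A,B,f,g)$ is in Configuration $\Two(h)$, and we are done unless
\begin{equation}\label{eq:few}
e(A,B)<\eps^3Kn\;.
\end{equation}
We assume~\eqref{eq:few}, and find Configuration $\One(h)$ in three steps.

\medskip\noindent
{\bf Step 1: Huge vertices.}
The second term of $g$ is there to make $\HH':=\HH\sm A$ negligible. Let $Q$ be
the set of those neighbours of $\HH$ that have fewer than $\eps K$ neighbours
outside $\HH$. By~\eqref{eq:degen},
\[
(k+\eps K)|Q|\le(1-\eps)K|Q|\le e(Q,\HH)\le k(|Q|+|\HH|)\;,
\]
and so $|Q|\le|\HH|/\eps$. Every other neighbour $u$ of $\HH$ has
$g^+(u)\ge\eps^2/(2\Omega)=2\kappa$. Therefore,
\[
2\kappa\big(\vol(\HH')-K|Q|\big)\le\sum_{v\in\HH'}g^+(\N(v))
\le K|\HH|+\kappa\,\vol(\HH')\;.
\]
With~\eqref{eq:huge} we obtain
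\begin{equation}\label{eq:Hprime}
\vol(\HH')\le K|\HH|/\kappa+2K|Q|\le\eps^3Kn\;.
\end{equation}

By Lemma~\ref{lem:flow}(a) and (c), each $v\in\LL\sm J$ has
$\df(v)\le\eps K+\deg(v,\HH')$. Hence either $v\in B$, or
$\deg(v,A)\le\deg(v,\HH')$. It follows that
\[
e(\LL\sm J,\HH)\le e(\LL\sm J,A)+\vol(\HH')\le e(B,A)+2\vol(\HH')\le3\eps^3Kn\;.
\]
Let $X$ be the set of vertices of $\LL\sm J$ with more than $\eps K$ neighbours in
$\HH$. Then $|X|\le3\eps^2n$, and all vertices of $X$ have degree $K$.

\medskip\noindent
{\bf Step 2: The surplus of $\LL$ over $\Sm$ does not lie in $I\cup J$.}
By Lemma~\ref{lem:flow}(c), each $v\in I_\LL\sm X$ has at least $(1-2\eps)K$
neighbours in $J$. As $g^+\ge1-\eps$ on $J$, and $\kappa\deg(v)\le\kappa\Omega K\le h$,
we get $I_\LL\sm X\subseteq A$. At most $K|J_\Sm|$ edges meet $J_\Sm$, so
\begin{equation}\label{eq:lower}
e(A,\LL)\ge(1-2\eps)K|I_\LL\sm X|-K|J_\Sm|\ge K\big(|I_\LL|-|J_\Sm|-3\eps n\big)\;.
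\end{equation}
Further, $I\sm A\subseteq\Sm\cup X$, so the vertices of $I\sm A$ have degree at
most $K$. Thus, by Lemma~\ref{lem:flow}(a),
\[
\sum_{b\in\LL}\df(b)\le\vol(\HH')+\sum_{v\in I\sm A}\deg(v)(1-m^+(v))
\le\vol(\HH')+K(|I|-|J|-\rho)\;.
\]
Each $b\in\LL\sm B$ has $2\deg(b,A)\le\df(b)$. Using~\eqref{eq:few}
and~\eqref{eq:Hprime}, we find that
\begin{equation}\label{eq:upper}
2e(A,\LL)\le2e(A,B)+\sum_{b\in\LL}\df(b)\le K\big(|I|-|J|-\rho+3\eps^3n\big)\;.
\end{equation}
Comparing~\eqref{eq:lower} and~\eqref{eq:upper} gives
\begin{equation}\label{eq:IJ}
|I_\LL|-|I_\Sm|+|J_\LL|-|J_\Sm|+\rho\le7\eps n\;.
\end{equation}

\medskip\noindent
{\bf Step 3: Configuration $\One$.}
By~\eqref{eq:surplus} and~\eqref{eq:IJ},
\[
|R_\LL|-|R_\Sm|-\rho\ge2\alpha n-|\HH|-7\eps n\ge\alpha n+2|X|\;.
\]
The arcs with tail in $R_\LL$ have total $m$-weight $|R_\LL|$. Of this weight,
none goes to $J$, at most $|R_\Sm|$ goes to $R_\Sm$, and at most
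$e(R,I)/(\eps K)\le\rho$ goes to $I$. The arcs meeting $X$ have $m$-weight at most
$2|X|$. So the arcs inside $C:=R_\LL\sm X$ have $m$-weight at least $\alpha n$,
and therefore $e(C,C)\ge\alpha\eps Kn\ge\eps^3Kn$.

Each $v\in C$ has at most $\eps K$ neighbours in $I$ and at most $\eps K$ in
$\HH$. Hence $2f^+(\N(v))\ge(1-2\eps)K$, and in particular
$f^+(\N(v))\ge\kappa\Omega K\ge\kappa\deg(v)$. Thus $(C,C,f,f)$ is in
Configuration $\One(h)$ and satisfies~\eqref{eq:rich}. \qed

\section{Cleaning}\label{sec:clean}

\begin{proof}[Proof of Lemma~\ref{lem:clean}]
Start from the given quadruple, and apply the following rules, in any order, as
long as one of them changes something. The two sets and the two functions are
updated separately, even if they are equal at the start.
\begin{enumerate}[(R1)]
\item If $0<f^+(v)<\gamma$, set $f$ to zero on all arcs with tail $v$. If
$0<f^-(v)<\gamma$, set $f$ to zero on all arcs with head $v$. Treat $g$ in the
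same way.
\item If a tail $v$ of $g$ has fewer than $\gamma K$ neighbours in $A$, set $g$ to
zero on all arcs with tail $v$.
\item Delete from $A$ a vertex with fewer than $\gamma K$ neighbours in $B$, or
from $B$ a vertex with fewer than $\gamma K$ neighbours in $A$.
\item Delete $a$ from $A$ if $g^+(\N(a))$ is less than $1-\eps$ times its initial
value.
\item Delete $b$ from $B$ if $f^+(\N(b))$ or $\deg(b,A)$ is more than $\eps K$
below its initial value.
\end{enumerate}
At the end, the inequalities for $a\in A$ hold with $(1-4\eps)K$ in place of $h$,
by (R4). By (R5), the left-hand sides of the inequalities for $b\in B$ have
dropped by at most $5\eps K$; here note that shrinking $A$ only enlarges
$\N(b)\sm A$. So we have a configuration with $h=(1-8\eps)K$. By (R1)--(R3), it is
clean provided that $A\ne\emptyset$.

Let $A^-$ and $B^-$ be the sets of vertices deleted by (R4) and (R5),
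respectively. Consider the total amount by which the quantities $g^+(\N(a))$
decrease, where each $a$ is counted only while it belongs to $A$. Rule (R1) is
applied to $g$ at most $2n$ times, and contributes at most $\gamma\Omega K$ each
time, because tails are not huge. Rule (R2) is applied at most $n$ times, and
contributes at most $\gamma K$ each time. By~\eqref{eq:rich}, each $a\in A^-$
accounts for at least $\eps\kappa\deg(a)$. Hence
\[
\eps\kappa\,\vol(A^-)\le3\gamma\Omega Kn\;.
\]
Similarly, the quantities $f^+(\N(b))$ decrease by at most $2\gamma\Omega Kn$ in
total. The quantities $\deg(b,A)$, counted while $b\in B$, decrease by at most
$\gamma Kn$ through (R3), and by at most $\vol(A^-)$ through (R4). Hence
\[
\eps K|B^-|\le3\gamma\Omega Kn+\vol(A^-)\;.
\]
As $B$ contains no huge vertices, the whole process decreases $e(A,B)$ by at most
\[
2\gamma Kn+\vol(A^-)+\Omega K|B^-|<\eps^3Kn\;,
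\]
by the choice of $\gamma$. So by~\eqref{eq:rich} we end with $e(A,B)>0$.
\end{proof}

\section{Embedding the tree}\label{sec:embed}

\subsection{Random splitting}

Suppose that the vertices of $G-\HH$ independently receive at most one random
label each, and let $V_i$ be the set of vertices with label $i$. A \emph{local sum
at} a vertex $v\in V(G)$ is a random variable $\sum_{u\in Z\cap V_i}c(u)$, where
$i$ is a label, $Z\subseteq\N(v)\sm\HH$ is a fixed set of at most $2K/\delta$
vertices, and $c:Z\to[0,1]$ is a fixed function. The bound on $|Z|$ is automatic
unless $v$ is huge.

\begin{lemma}\label{lem:LLL}
Let at most $1/\zeta$ local sums be given at each vertex of $G$. With positive
probability, all of them are within $\zeta K$ of their expectations.
\end{lemma}

\begin{proof}
Hoeffding's inequality says that a sum of $s$ independent $[0,1]$-valued variables
deviates from its mean by more than $x$ with probability at most $2\exp(-2x^2/s)$.
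So each local sum fails with probability at most $p:=2\exp(-\zeta^2\delta K)$. A
label enters at most $\Omega K/\zeta$ sums, since labelled vertices are not huge.
Thus each failure event is mutually independent of all but at most
$d:=2\Omega K^2/(\delta\zeta)$ others. The Local Lemma (see~\cite{AS}) says that
such events can be avoided simultaneously if $\mathrm ep(d+1)\le1$, and this holds
as $k$ is large.
\end{proof}

We now reserve a set $V_0$ for the vertices of $W$, and two sets $V_1,V_2$ for two
groups of shrubs. Huge vertices are not split.

\begin{lemma}\label{lem:split}
Let $(A,B,f,g)$ be a clean Configuration $\One(h)$ or $\Two(h)$ with
$h=(1-8\eps)K$, and let $t_1,t_2\ge0$ satisfy $t_1+t_2\le k$. Then there are a
partition $V(G)\sm\HH=V_0\cup V_1\cup V_2$ and, for $i=1,2$, $\delta$-robust
fractional matchings $f_i,g_i$ supported on arcs inside $V_i$, such that the
following hold.
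\begin{enumerate}[(a)]
\item Every vertex of $A$ has more than $|W|$ neighbours in $B\cap V_0$. Every
vertex of $B$, and every tail of $g_1$, has more than $|W|$ neighbours in
$A\cap(V_0\cup\HH)$.
\item Each $f_i$ is balanced, and so is $g_i$ if $g$ is.
\item For $i=1,2$, the inequalities~\eqref{eq:c1} or~\eqref{eq:c2} of the
configuration remain true when $f$, $g$, $\deg(b,A)$ and $h$ are replaced by
$f_i$, $g_i$, $\deg(b,A\cap(V_i\cup\HH))$ and $t_i+\eta K/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $p_i:=t_i/K+\eta$ for $i=1,2$, and $p_0:=1-p_1-p_2\ge\eta$. Put each vertex of
$G-\HH$ into $V_i$ with probability $p_i$. We apply Lemma~\ref{lem:LLL} to the
following sums, for $i=1,2$.
\begin{itemize}
\item $|Z\cap V_0|$, where for each degree condition in the definition of a clean
configuration we fix a set $Z$ of $\lceil\gamma K\rceil$ neighbours witnessing it.
\item $\gamma K\sum_{u\in V_i}g(v,u)$ and $\gamma K\sum_{u\in V_i}g(u,v)$ for
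$v\notin\HH$, and the same sums for $f$.
\item $g^+(Z\cap V_i)$ for $a\in A$, where $Z\subseteq\N(a)$ is a set of at most
$K/\gamma+1$ tails of $g$ with $g^+(Z)\ge\min\{g^+(\N(a)),K\}$. Such a set exists
since $g$ is $\gamma$-robust.
\item $f^+(\N(b)\cap V_i)$, $f^+((\N(b)\sm A)\cap V_i)$ and $\deg(b,A\cap V_i)$ for
$b\in B$.
\end{itemize}
On the arcs inside $V_i$, set $f_i:=(1-\eps)f/p_i$ and $g_i:=(1-\eps)g/p_i$. Every
tail of $g_1$ is a tail of $g$, so the first item gives (a), as
$\eta\gamma K-\zeta K>4k/D$.

By the second item, $\sum_{u\in V_i}g(v,u)$ is within $\zeta/\gamma\le\eps p_i\gamma$
of $p_ig^+(v)$. As $g^+(v)$ is either zero or at least $\gamma$, we get
\[
(1-2\eps)g^+(v)\le g_i^+(v)\le g^+(v)\qquad\text{for all $v\in V_i$.}
\]
The same holds for $g^-$, $f^+$ and $f^-$. Hence $f_i$ and $g_i$ are
$\delta$-robust fractional matchings, and (b) holds. By these bounds and the last
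two items, each left-hand side in (c) is at least
\[
(1-2\eps)(p_ih-5\zeta K)\ge p_iK-11\eps K\ge t_i+\eta K/2\;.\qedhere
\]
\end{proof}

\subsection{Embedding shrubs}

The first of the two lemmas below will be used in Configuration $\Two$, and the
second in Configuration $\One$.

\begin{lemma}\label{lem:greedy}
Let $g$ be a $\delta$-robust fractional matching, and let $U,Z\subseteq V(G)$ with
$|U|\le K$. Suppose that the arcs with tail in $Z$ and no end in $U$ have total
weight at least $\eps K$. Then every rooted tree of order at most $D$ has a
$g$-copy in $G-U$ whose root lies in $Z$.
\end{lemma}

\begin{proof}
Form a bipartite graph $\Gamma$ with a node $u'$ for each tail $u$ of $g$, a node
$v''$ for each head $v$ of $g$, and an edge $u'v''$ of weight $g(u,v)$ for each arc
of positive weight. The edges at any node have total weight at least $\delta$.

First delete the edges whose arcs meet $U$; these have weight at most $K$. Then,
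as long as some node has degree between $1$ and $D-1$, delete all its edges. Say
this is done $s$ times. Each time we delete weight at most $D/(\delta K)$. The $s$
nodes are distinct and have lost all their edges, so
\[
\delta s\le2\Big(K+\frac{sD}{\delta K}\Big)\;.
\]
As $k$ is large, this gives $s\le4K/\delta$. Hence the $s$ steps delete weight at
most $4D/\delta^2<\eps K$, and some edge $u'v''$ with $u\in Z$ survives.

Every non-isolated node now has degree at least $D$, and its neighbours represent
distinct vertices of $G-U$. So we can map the root to $u$ and embed the tree
greedily along surviving edges, always choosing an unused vertex of $G$.
\end{proof}

\begin{lemma}\label{lem:tiling}
Let $g$ be a balanced $\delta$-robust fractional matching, and let $\mathcal S$ be
a family of shrubs of total order $t$. For a rooted tree $F$, let $n_F$ be the
number of members of $\mathcal S$ isomorphic to $F$. Then there is a family of
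vertex-disjoint $g$-copies of rooted trees such that, for every $F$, every vertex
$v$ with $2g^+(\N(v))\ge t+\eps K$ is adjacent to the roots of at least $n_F$
copies of $F$ in the family.
\end{lemma}

\begin{proof}
Take one representative $F$ of each isomorphism type in $\mathcal S$. There are at
most $D^D$ of them, and their vertices will be our labels. Let
$\beta:=\eps/D^{D+2}$. For a label $x$ of depth $j$ in $F$, put
\[
q_x:=\frac{n_F+(j+1)\beta K}{t+\eps K}\;.
\]
Then $\sum_xq_x\le1$. If $y$ is a child of $x$ then $q_y\ge q_x+\beta$, because
$t+\eps K\le K$. Give a vertex $u$ the label $x$ with probability $2q_xg^+(u)$ if
$x$ has even depth, and with probability $2q_xg^-(u)$ if $x$ has odd depth. These
probabilities sum to at most $1$, as $g$ is balanced. Let $V_x$ be the set of
vertices labelled $x$.

For each arc of positive weight let
\[
c(u,v):=\frac{g(u,v)}{g^+(u)\,g^-(v)}\le\frac1{\delta^3K}\;,
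\]
and let $c(u,v):=0$ otherwise. If $u$ is a tail of $g$ and $x$ has odd depth, then
$\sum_{v\in V_x}c(u,v)$ has expectation $2q_x$. If $v$ is a head of $g$ and $x$ has
even depth, then $\sum_{u\in V_x}c(u,v)$ has expectation $2q_x$. Multiplied by
$\delta^3K$, these are local sums.

Next, for each $v$ with $2g^+(\N(v))\ge t+\eps K$, use robustness to fix a set
$Z_v\subseteq\N(v)$ of at most $2K/\delta$ tails with $2g^+(Z_v)\ge t+\eps K$. If
$r$ is the root of $F$, then the local sum $|Z_v\cap V_r|$ has expectation
$2q_rg^+(Z_v)\ge n_F+\beta K$.

As $\zeta\le\delta^3\beta$, Lemma~\ref{lem:LLL} gives a labelling in which all the
sums of $c$ above are within $\beta$ of their expectations, and
$|Z_v\cap V_r|\ge n_F$ for all these $v$ and $r$.

Let $y$ be a child of $x$. Consider the edges of $G$ between $V_x$ and $V_y$,
oriented from the label of even depth to the label of odd depth, and weighted by
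$c$. The weight at each vertex of $V_x$ is at least $2q_y-\beta\ge q_x+q_y$. The
weight at each vertex of $V_y$ is at most $2q_x+\beta\le q_x+q_y$. So every subset
of $V_x$ has at least as many neighbours in $V_y$ as it has elements, and by Hall's
theorem there is a matching of $V_x$ into $V_y$. Fix one such matching for each
edge of each $F$. Following them from the root, we extend all vertices of $V_r$ to
vertex-disjoint $g$-copies of $F$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:embed}}

Let $(A,B,f,g)$ be the clean configuration. We divide the shrubs into two families.
\begin{itemize}
\item In $\One$, let $\mathcal S_1$ and $\mathcal S_2$ consist of the shrubs
anchored in $W_A$ and in $W_B$, respectively.
\item In $\Two$, let $\mathcal S_1$ consist of the internal shrubs, and
$\mathcal S_2$ of the end shrubs.
\end{itemize}
In both cases the members of $\mathcal S_1$ are anchored in $W_A$, and the members
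of $\mathcal S_2$ are end shrubs. Let $t_i$ be the total order of $\mathcal S_i$,
and apply Lemma~\ref{lem:split}. In $\One$, also apply Lemma~\ref{lem:tiling} to
$(g_1,\mathcal S_1)$ and to $(f_2,\mathcal S_2)$. This gives a tiling inside $V_1$
and a tiling inside $V_2$.

\medskip\noindent
{\bf Stage 1: $W$ and $\mathcal S_1$.}
We work from the root of $T$ downwards. We map $W_A$ to $A\cap(V_0\cup\HH)$, we map
$W_B$ to $B\cap V_0$, and we map each shrub of $\mathcal S_1$ to a $g_1$-copy, which
lies in $V_1$. Both target sets for $W$ are non-empty by
Lemma~\ref{lem:split}(a), so the root can be placed.

Suppose that the parent of $w\in W$ has been embedded. Either the parent is in $W$
and has the other colour, or $w\in W_A$ and the parent has even depth in a shrub of
$\mathcal S_1$. In the latter case the parent is mapped to a tail of $g_1$. In both
cases Lemma~\ref{lem:split}(a) provides an unused image for $w$.

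Suppose that the anchor of $F\in\mathcal S_1$ has been mapped to $a\in A$. In
$\One$ we have $2g_1^+(\N(a))\ge t_1+\eps K$. So $a$ is adjacent to the roots of at
least $n_F$ copies of $F$ in the first tiling. Fewer than $n_F$ of them have been
used, and we take an unused one. In $\Two$, let $U$ be the set of used vertices of
$V_1$. The arcs with tail in $\N(a)$ and no end in $U$ have $g_1$-weight at least
$g_1^+(\N(a))-t_1\ge\eta K/2$, so Lemma~\ref{lem:greedy} embeds $F$.

\medskip\noindent
{\bf Stage 2 in Configuration $\One$.}
Each shrub of $\mathcal S_2$ has its anchor mapped to some $b\in B$, and
$2f_2^+(\N(b))\ge t_2+\eps K$. We embed these shrubs in the second tiling, exactly
as above. This completes the embedding.

\medskip\noindent
{\bf Stage 2 in Configuration $\Two$.}
Let $\mathcal B$ be the family of shrubs that are anchored in $W_B$ and have at
least two vertices. By Lemma~\ref{lem:cut}(c), its total order is at most $t_2/2$.
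We proceed in four rounds.

\emph{Round 1.} As long as possible, take a shrub of $\mathcal B$ not yet
started, and map its root to an unused vertex of $A\cap(V_2\cup\HH)$ adjacent to
the image of its anchor. The rest of the shrub is postponed. Let $q$ be the number
of roots placed in this way.

\emph{Round 2.} We embed the other shrubs of $\mathcal B$ in $V_2$, one at a time.
Their total order is at most $t_2/2-2q$. Let $b$ be the image of the anchor of one
of them. As Round~1 has stopped, $\deg(b,A\cap(V_2\cup\HH))\le q+|W|$. So
Lemma~\ref{lem:split}(c) gives
\[
f_2^+(\N(b)\sm A)\ge\frac{t_2}2+\frac{\eta K}4-\frac32(q+|W|)\;.
\]
Consider the arcs with tail in $\N(b)\sm A$. A vertex used in Round~1 lies in $A$,
so it can only be the head of such an arc. Since $f_2$ is balanced, it blocks
weight at most $\frac12$. A vertex used in Round~2 blocks weight at most $1$, and no
other vertex of $V_2$ has been used. The unblocked weight is thus at least
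\[
\frac{t_2}2+\frac{\eta K}4-\frac32(q+|W|)-\frac q2-\Big(\frac{t_2}2-2q\Big)
=\frac{\eta K}4-\frac32|W|\ge\eps K\;,
\]
and Lemma~\ref{lem:greedy}, applied to $f_2$, embeds the shrub.

\emph{Round 3.} We embed in $V_2$ the end shrubs anchored in $W_A$, and the subtrees
hanging from the $q$ roots of Round~1. Each of these trees has at most $D$ vertices
and must be attached to some $a\in A$. At most $t_2$ vertices of $V_2$ are ever
used, and $g_2^+(\N(a))\ge t_2+\eta K/2$. So Lemma~\ref{lem:greedy}, applied to
$g_2$, embeds them one after another.

\emph{Round 4.} Only leaves of $T$ attached to $W_B$ remain. The vertices of $B$
have degree at least $K>k$, so these leaves can be embedded greedily.

\medskip
This proves Lemma~\ref{lem:embed}, and with it Theorem~\ref{thm:main}. \qed

\end{document}
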